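\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Every knot-like complex occurs in integral Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{57K10, 57K18}
\keywords{Knots, Concordance, Khovanov homology, Rasmussen invariants, Torsion}

\begin{document}
\begin{abstract}
Every knot-like complex is shown to be a direct summand of the universal Khovanov complex of a topologically slice knot. Hence Lewark's concordance homomorphism is surjective, the Rasmussen invariants of all characteristics are linearly independent, and Khovanov homology contains torsion of every order.
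\end{abstract}
\maketitle

\section{Introduction}
Rasmussen's invariant $s_0$ is a homomorphism from the smooth concordance group $\mathcal C$ to $2\Z$, defined using rational Khovanov homology \cite{Kho00,Ras10}. Each prime $p$ gives a variant $s_p$ \cite{MTV07}. All of these are derived from one object, the universal Khovanov complex $C(K)$ of a knot $K$, which is a complex over $\Z[G]$. This paper determines which complexes can appear in it.

We use Lewark's terminology \cite{Lew24}. Let $Z=\Z[G]/(G-1)$. A complex over $\Z[G]$ is \emph{admissible} if it is graded free of finite rank, with even quantum shifts. It is \emph{knot-like} if, in addition, the homology of its tensor product with $Z$ is a single copy of $Z$ in degree~$0$. Two knot-like complexes are \emph{$Z$-equivalent} if there are grading-preserving chain maps in both directions that induce isomorphisms on this homology. Lewark showed that the equivalence classes form a group $\mathcal G$, and that $K\mapsto C(K)$ induces a homomorphism $S\colon\mathcal C\to\mathcal G$ which determines all the $s_c$. Dunfield--Lipshitz--Sch\"utz independently gave a closely related construction \cite{DLS23}.

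The group $\mathcal G$ is large. Lewark found a subgroup $\Z^{\oplus\infty}$ generated by so-called staircases. Recently, Lipshitz found subgroups $(\Z/2)^{\oplus\infty}$, as well as $\Z^{\oplus\infty}$ summands on which all $s_c$ vanish \cite{Lip26}. Much less has been known about the image of $S$, which is the subject of \cite[Question~7.10]{Lew24}. Its infinite rank is obtained in \cite[Theorem~1.4]{Lew24} only under a conjecture on Whitehead doubles. Likewise, the $s_c$ are conjectured to be linearly independent, but to our knowledge this has been confirmed only for a few small primes, by computer \cite{LS14,Sch22,LZ24}. We prove the following.

\begin{theorem}\label{thm:summand}
For every knot-like complex $C$, there are a topologically slice knot $K$ and an admissible complex $C'$ such that $C(K)$ is homogeneously homotopy equivalent to $C\oplus C'$.
\end{theorem}

The summand $C'$ cannot be omitted, since the graded Euler characteristic of $C$ need not be a Jones polynomial. It is invisible to $S$, however, so the geography question has the following answer.

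\begin{theorem}\label{thm:onto}
The homomorphism $S\colon\mathcal C\to\mathcal G$ is surjective, and so is its restriction to the subgroup $\mathcal C_{TS}$ of topologically slice knots.
\end{theorem}

In particular, all staircases and all of Lipshitz's classes come from knots. Part (i) of the next theorem answers a question of Lipshitz--Sarkar \cite[Question~6.2]{LS14} and proves a conjecture of Sch\"utz \cite[Conjecture~1.3]{Sch22}.

\begin{theorem}\label{thm:rasmussen}\mbox{}
\begin{enumerate}[label=(\roman*)]
\item Let $n_0,n_2,n_3,n_5,\ldots$ be even integers. There is a knot $K$ with $s_c(K)=n_c$ for all $c$ if and only if $n_p=n_0$ for all but finitely many primes $p$. The knot may be chosen topologically slice. In particular, $s_0,s_2,s_3,s_5,\ldots$ are linearly independent.
\item The group $\mathcal C_{TS}$ has a direct summand $\Z^{\oplus\infty}$ on which $S$ is injective and all $s_c$ vanish.
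\end{enumerate}
\end{theorem}

Summands of infinite rank in $\mathcal C_{TS}$ are known from knot Floer homology \cite{OSS17}; the point of (ii) is that Khovanov homology detects one.

Theorem~\ref{thm:summand} also has consequences unrelated to concordance. The strongest earlier results that we know of in this direction are links with torsion of order $p^r$ for $p\in\{3,5,7\}$ and all $r$ \cite{MS21}, and a knot with $X$-torsion order~$4$ \cite{Sch24}.

\begin{theorem}\label{thm:torsion}\mbox{}
\begin{enumerate}[label=(\roman*)]
\item For every $m\geq2$, there is a knot whose reduced and unreduced integral Khovanov homologies both have a summand $\Z/m$.
\item For every $r\geq1$, there is a knot $K$ such that the homology of $C(K)\otimes\mathbb F[G]$ has a summand $\mathbb F[G]/(G^r)$ for every field $\mathbb F$.
\end{enumerate}
\end{theorem}

The knots that we construct are very large. We do not settle Lewark's conjecture on the particular knots $W^+_{3n}(T_{2,2n+1})$, nor do we determine the isomorphism type of $\mathcal G$.

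The proof treats the complex of a link as a module over a ring with one variable for each component. One family of links, built from the full twist on three strands, supplies basic modules. Joining components by highly twisted bands combines these into a module associated with any given flag complex. Pairing two such modules produces the chain complex of any filtered space that is homotopy equivalent to a sphere, and every knot-like complex is of that form.

Several ingredients are borrowed. That long twist regions approximate Hochschild homology is an idea of Rozansky \cite{Roz10}. The invariance of module structures coming from marked points goes back to Hedden--Ni \cite{HN13}. The complex of the full twist on three strands is well known; compare \cite{CK12}. Our models in Section~\ref{sec:flag} are versions of the cellular resolutions of Bayer--Sturmfels \cite{BS98}.

\subsection*{Structure of the paper}
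Section~\ref{sec:prelim} fixes conventions and defines realizable complexes. Section~\ref{sec:rules} lists four rules for producing them, and Section~\ref{sec:why} proves the rules. The realization argument in the next two sections uses Khovanov homology only through these rules. Section~\ref{sec:flag} realizes the modules of flag complexes, and Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:summand}. The other theorems are deduced in Section~\ref{sec:further}.

\section{Preliminaries on marked links}\label{sec:prelim}
Write $k=\Z[G]$, with $G$ in quantum degree $-2$. Tensor products and duals are over $k$ unless stated otherwise. Differentials raise the homological degree, so an $r$-dimensional cell of a space sits in degree $-r$ of its chain complex. A \emph{shift} of a complex is an overall shift of both gradings.

Let $A=k[X]/(X^2+GX)$ and $v=X+G$. Then $vX=0$, $v^2=Gv$, and $\{1,v\}$ is a $k$-basis of $A$. We regard $k$ as the $A$-module $A/(X)$. For a finite set $V$, let $R_V=\bigotimes_{i\in V}A$, with elements $X_i$ and $v_i$ coming from the $i$-th factor. Put $v_B=\prod_{i\in B}v_i$ for $B\subset V$. The $v_B$ form a $k$-basis of $R_V$. The ideal $v_BR_V$ has the basis $\{v_T\mid T\supset B\}$, and it is the common kernel of the $X_i$ with $i\in B$.

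We call $M$ a \emph{retract} of $N$ if the identity of $M$ factors through a shift of $N$ in the derived category of graded $R_V$-modules. For admissible complexes over $R_\varnothing=k$, this means that a shift of $N$ is homotopy equivalent to $M\oplus M'$ for some admissible $M'$.

A \emph{$V$-marked diagram} is an unoriented diagram $D$ of a link with $|V|+1$ components. One component carries a base point $p_0$, and each of the others carries one point $p_i$ with $i\in V$. Let $C(D)$ be the Khovanov complex for the Frobenius algebra $A$, with comultiplication $1\mapsto 1\otimes X+X\otimes1+G$, reduced by setting $X=0$ at $p_0$. It is defined up to shift, and for $V=\varnothing$ it is the universal complex of a knot.

The \emph{dot} at a point of $D$ is the chain map that multiplies by $X$ on the circle through that point. We make $C(D)$ a complex of $R_V$-modules by letting $X_i$ act either as the dot $Y_i$ at $p_i$ or as its \emph{conjugate} $-G-Y_i$. This choice is part of the marking. We set $X_0=Y_0=0$.

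\begin{definition}
A complex of graded $R_V$-modules that is free of finite rank over $k$ is \emph{realizable} if it is a retract of $C(D)$ for some $V$-marked diagram $D$.
\end{definition}

Finally, let $j\in V$ and $i\in (V\setminus\{j\})\cup\{0\}$. For a bounded complex $M$ over $R_V$, let $\mu_{ij}M$ be the total complex of
\[
\cdots\longrightarrow q^{-6}M\xrightarrow{X_i-X_j}q^{-4}M\xrightarrow{X_i+X_j+G}q^{-2}M\xrightarrow{X_i-X_j}M,
\]
regarded as a complex over $R_{V\setminus\{j\}}$. The functor $\mu_{ij}$ preserves quasi-isomorphisms, and hence retracts. For $A\otimes A$, the sequence above is the usual free resolution of the bimodule $A$. Therefore, if $M'$ and $M''$ are $k$-free $A$-modules acted on by $X_i$ and $X_j$ respectively, then
\begin{equation}\label{eq:H0}
H^0\mu_{ij}(M'\otimes M'')=M'\otimes_AM'',
\end{equation}
and there is no other homology if $M'$ or $M''$ is free over $A$.

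\section{Four rules for realizable complexes}\label{sec:rules}
Realizability clearly passes to retracts. We will need only the following further facts about it.
\medskip
\begin{enumerate}
\item\label{r:dual} If $M$ is realizable, then so is $M^*=\Hom_k(M,k)$.
\item\label{r:sum} If $M$ and $M'$ are realizable over $R_V$ and $R_{V'}$, then $M\otimes M'$ is realizable over $R_{V\sqcup V'}$.
\item\label{r:band} If $M$ is realizable, then so is every retract of $\mu_{ij}M$ that is free of finite rank over $k$.
\item\label{r:star} For a finite set $T$ and $x\notin T$, the ideal $(v_x,v_T)\subset R_{\{x\}\cup T}$ is realizable.
\end{enumerate}

\section{Why the rules hold}\label{sec:why}
Rule \eqref{r:dual} follows by taking the mirror image, and rule \eqref{r:sum} by taking the connected sum at the base points. The usual isomorphisms for these operations respect dots. For the other two rules we use Bar-Natan's complexes of tangles, with delooping and cancellation \cite{BN05,BN07}. A homotopy equivalence of complexes of tangles in a disk commutes with all dots outside that disk.

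\begin{lemma}\label{lem:finger}
Let $D'$ arise from $D$ by a Reidemeister II move that pushes the arc containing $p_j$ across another strand, carrying $p_j$ along at its tip. After conjugating $X_j$, the complexes $C(D')$ and $C(D)$ are isomorphic, up to shift, in the derived category of $R_V$.
\end{lemma}
\begin{proof}
Write the differential of $C(D')$ as $d'+d''$, where $d'$ comes from the two new crossings. By the local invariance under the move, the homology of $d'$ is concentrated in one degree of the grading given by these crossings. Equipped with $d''$, this homology is $C(D)$. Canonical truncation with respect to $d'$ now gives a zigzag of $R_V$-linear quasi-isomorphisms between $C(D')$ and this homology.

Dots outside the disk of the move induce the corresponding dots on $C(D)$. If two points of a strand are separated by one of the new crossings, then the sum of their dots and $G$ is the graded commutator of $d'$ with the reversed saddle at that crossing. So the dot at the tip induces the conjugate of the dot at $p_j$ in $D$.
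\end{proof}

\begin{proof}[Proof of rule \eqref{r:band}]
Let $M$ be a retract of $C(D)$. By Lemma~\ref{lem:finger}, we may assume that $p_i$ and $p_j$ lie on the boundary of a common region. In that region, join the two arcs by a band with $n$ half twists, attached next to $p_i$ and $p_j$. The band joins different components, so after forgetting $p_j$ we obtain a $(V\setminus\{j\})$-marked diagram $D_n$.

Let $\mathbf 1$ be the tangle given by the untwisted band, and $e$ the tangle given by cutting the band. For the appropriate handedness, the complex of the twist region is homotopy equivalent to
\begin{equation}\label{eq:twist}
\mathbf 1\xrightarrow{\text{saddle}}e\xrightarrow{Y_i-Y_j}e\xrightarrow{Y_i+Y_j+G}e\xrightarrow{Y_i-Y_j}\cdots\longrightarrow e,
\end{equation}
with $n$ copies of $e$. This is the standard computation of \cite[Section~6.2]{Kho00}, which follows by induction from delooping and cancellation. Each copy of $e$ contributes a copy of $C(D)$. Whichever conventions are used for $X_i$ and $X_j$, the two alternating maps are $\pm(X_i-X_j)$ and $\pm(X_i+X_j+G)$ in some order. Choose the parity of $n$ so that the last map is $\pm(X_i-X_j)$.

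Use \eqref{eq:twist} to compute $C(D_n)$, and define an $R_{V\setminus\{j\}}$-linear map
\[
\varphi_n\colon\mu_{ij}C(D)\longrightarrow C(D_n).
\]
Up to signs, it is the identity on the last $n$ copies of $C(D)$, the saddle $e\to\mathbf 1$ on the preceding copy, and zero on the others. It is a chain map because the composite $e\to\mathbf 1\to e$ equals $Y_i+Y_j+G$, and because the saddle annihilates $Y_i-Y_j$. The homology of its cone lies in degrees at most $c-n$, for a constant $c$ independent of $n$.

Now let $N$ be a bounded retract of $\mu_{ij}M$, and hence of $\mu_{ij}C(D)$. For large $n$, there are no non-zero morphisms in the derived category from $\operatorname{Cone}(\varphi_n)[-1]$ to $N$. So the retraction $\mu_{ij}C(D)\to N$ factors through $\varphi_n$, and $N$ is a retract of $C(D_n)$.
\end{proof}

For the last rule, let $\mathbf 1,e_1,e_2,e_1e_2,e_2e_1$ be the five crossingless tangles on three strands.

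\begin{lemma}\label{lem:fulltwist}
Up to shift, the complex of the positive full twist on three strands is homotopy equivalent to a complex $\Phi$ in degrees at most $0$ that ends with
\[
\Phi^{-1}=q^{-2}(e_1e_2\oplus e_2e_1)\longrightarrow\Phi^0=q^{-1}(e_1\oplus e_2).
\]
The four components of this map are saddles, up to sign. With suitable signs, the saddles $q^{-1}e_i\to\mathbf 1$ define a chain map $\eta\colon\Phi\to\mathbf 1$.
\end{lemma}
\begin{proof}
Let $\beta$ be the complex of the half twist $\sigma_1\sigma_2\sigma_1$, starting in degree~$0$. Delooping once and cancelling twice gives
\[
\beta\simeq\bigl[\mathbf 1\to q(e_1\oplus e_2)\to q^2(e_1e_2\oplus e_2e_1)\bigr],
\]
where all components are saddles up to sign. Reidemeister I and II moves give $\beta e_1\simeq t^2q^3e_2e_1$ and $\beta e_2\simeq t^2q^3e_1e_2$, where $t$ denotes the homological shift. It follows that $\beta e_1e_2\simeq t^2q^3e_2$ and $\beta e_2e_1\simeq t^2q^3e_1$.

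Expanding the second factor of $\beta\beta$, we get a complex with the terms of $\beta$ in degrees $0,1,2$, with $q^4(e_2e_1\oplus e_1e_2)$ in degree $3$, and with $q^5(e_2\oplus e_1)$ in degree $4$. The components of the last differential are the images of saddles under composition with $\beta$, which is an equivalence of the homotopy category. The morphism groups in question are infinite cyclic and generated by saddles. So these components are again saddles up to sign. Shifting by $t^{-4}q^{-6}$ gives $\Phi$.

The two composites of saddles $e_1e_2\to e_i\to\mathbf 1$ agree, and the same holds for $e_2e_1$. Hence $\eta$ exists provided that the product of the four signs is $+1$. Suppose that it is $-1$. Close up the full twist, with the base point on the middle strand. The top homology is the cokernel of a map $k^2\to A^2$ given by $v$ times an integer matrix of determinant $\pm2$. It therefore has $2$-torsion after setting $G=1$. But for $G=1$ the Frobenius algebra is diagonalizable, and the homology of every link is free abelian \cite{Tur20}. This is a contradiction.
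\end{proof}

\begin{proof}[Proof of rule \eqref{r:star}]
Write $R=R_{\{x\}\cup T}$, $J=(v_x,v_T)$ and $T=\{t_1,\dots,t_m\}$. If $m=0$, then $J=R$ is the complex of the two-component unlink. So let $m\geq1$.

Close the third strand of the full twist, obtaining a tangle with two open strands and one closed component. Stack $m$ copies of this tangle, and mark their closed components by $t_1,\dots,t_m$ from bottom to top. Then close up the two remaining strands, placing $p_x$ on the closing arc of the first and $p_0$ on that of the second. All variables act as dots. Replacing each full twist by $\Phi$ gives an $R$-linear homotopy equivalence from the complex of this diagram to a complex $E$ in degrees at most~$0$. The maps $\eta$ give an $R$-linear chain map from $E$ to the complex $R$ of the unlink, which we also call $\eta$.

Closing the third strand turns $e_1$ into a tangle $\mathsf a$, which consists of a cup, a cap and a marked circle. It turns $e_2$ into a tangle $\mathsf b$, which consists of two parallel strands with the mark on the second. It turns one of $e_1e_2$ and $e_2e_1$ into a tangle $\mathsf c$, which consists of a cup and a cap with the mark on the lower arc.

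The summands of $E^0$ correspond to words in $\mathsf a$ and $\mathsf b$, read from bottom to top. If a word contains $\mathsf a$, then $p_x$ and $p_0$ lie on the same circle, so $X_x$ acts as zero. On the word $\mathsf b^m$, all $X_t$ with $t\in T$ act as zero. Hence $\eta(E^0)\subset v_xR+v_TR=J$. It remains to find a subcomplex of $E$ that $\eta$ maps quasi-isomorphically to $J$.

Consider the words $\mathsf b^j\mathsf a^{m-j}$ for $0\leq j\leq m$, and $\mathsf b^{j-1}\mathsf c\,\mathsf a^{m-j}$ for $1\leq j\leq m$. In the corresponding summands of $E$, let $N_j$ and $N'_j$ be the $R$-submodules generated by the elements $n_j$ and $n'_j$ that label every circle by $1$. Put $B_j=\{x,t_1,\dots,t_j\}$. The marks on the base circle are those in $B_j$, except for the word $\mathsf b^m$, where they are those in $T$. All other marks lie on separate circles. Splitting a marked circle off the base circle multiplies by its variable $v$, and merging a circle labelled $1$ into the base circle does nothing. Thus
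\[
dn'_j=\pm v_{t_j}n_{j-1}\pm n_j\quad(j<m),\qquad dn'_m=\pm v_{t_m}n_{m-1}\pm v_xn_m,
\]
and the $N_j$ and $N'_j$ span a subcomplex. For the same reason, $\eta$ maps $N_j$ isomorphically onto $v_{B_j}R$ for $j<m$, and $N_m$ isomorphically onto $v_TR$.

Cancel the isomorphisms $N'_j\to N_j$ for $1\leq j<m$. What remains is $N'_m\to N_0\oplus N_m$. Together with $\eta$, this is the exact sequence
\begin{equation}\label{eq:interval}
0\longrightarrow v_xv_TR\longrightarrow v_xR\oplus v_TR\longrightarrow J\longrightarrow0.
\end{equation}
So $J$ is a retract of $E$.
\end{proof}

\section{The modules of flag complexes}\label{sec:flag}
We first put the rules into combinatorial form. Consider the $A$-modules and maps
\[
M_-=vA\ \hookrightarrow\ M_0=A\ \twoheadrightarrow\ M_+=A/(X),
\]
and order the signs by ${-}<0<{+}$.

\begin{definition}
A \emph{$V$-labelled complex} is a complex $P$ of free abelian groups with a finite basis, in which each basis element $\gamma$ has a \emph{level} $n(\gamma)\in\Z$ and \emph{signs} $\varepsilon_i(\gamma)\in\{-,0,+\}$ for $i\in V$. We require that $n(\gamma')\leq n(\gamma)$ and $\varepsilon_i(\gamma')\geq\varepsilon_i(\gamma)$ whenever $\gamma'$ occurs in $d\gamma$. Let
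\[
\la P\ra=\bigoplus_\gamma q^{-2n(\gamma)}\bigotimes_{i\in V}M_{\varepsilon_i(\gamma)}.
\]
The component of its differential from $\gamma$ to $\gamma'$ is the product of the coefficient of $\gamma'$ in $d\gamma$, of $G^{n(\gamma)-n(\gamma')}$, and of the maps between the modules $M_\varepsilon$. We call $P$ realizable if $\la P\ra$ is.
\end{definition}

For $V=\varnothing$, the complexes $\la P\ra$ are precisely the admissible ones, and $P=\la P\ra\otimes Z$.

\begin{lemma}\label{lem:moves}
The following operations preserve realizability of labelled complexes.
\begin{enumerate}[label=(\roman*)]
\item \emph{Dualizing.} Pass to the dual complex and negate all levels and signs.
\item \emph{Grounding $j$.} Raise the level by one where $\varepsilon_j={-}$, and forget $j$.
\item \emph{Merging $j$ into $i$,} provided that $\varepsilon_i$ never takes the value $+$. Raise the level by one where $\varepsilon_i=\varepsilon_j={-}$, replace $\varepsilon_i$ by $\varepsilon_j$ where $\varepsilon_i=0$, and forget $j$.
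\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{(i):} The Frobenius form of $A$ identifies the dual of the sequence $M_-\to M_0\to M_+$ with a shift of the same sequence. Now apply rule \eqref{r:dual}.

\textbf{(iii):} Let $P'$ be the new labelled complex. We have
\[
M_0\otimes_AM_\varepsilon=M_\varepsilon,\qquad M_-\otimes_AM_-=q^{-2}M_-,\qquad M_-\otimes_AM_+=M_-.
\]
Under these identifications, $\la P'\ra$ is obtained from $\la P\ra$ by replacing the factors $M_{\varepsilon_i}\otimes M_{\varepsilon_j}$ of each summand by $M_{\varepsilon_i}\otimes_AM_{\varepsilon_j}$. So \eqref{eq:H0} gives a chain map $\mu_{ij}\la P\ra\to\la P'\ra$.

Consider the sequence of free modules
\[
\tilde M_-=q^{-2}A\xrightarrow{\ v\ }\tilde M_0=A\xrightarrow{\ 1\ }\tilde M_+=A.
\]
Sending $1$ to $v$, $1$ and $1$ respectively defines a map of sequences $\tilde M_\bullet\to M_\bullet$. It becomes an isomorphism upon applying $k\otimes_A{-}$, or equivalently $M_-\otimes_A{-}$.

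Form a complex $\tilde P$ from $\la P\ra$ by replacing the $j$-th factor $M_{\varepsilon_j}$ by $\tilde M_{\varepsilon_j}$ in the summands with $\varepsilon_i={-}$. The components of the differential that lead from these summands to summands with $\varepsilon_i=0$ are precomposed with $\tilde M_\bullet\to M_\bullet$. There is then a chain map $\tilde P\to\la P\ra$. In every summand of $\tilde P$, the $i$-th or the $j$-th factor is free over $A$. Hence the composite
\[
\mu_{ij}\tilde P\longrightarrow\mu_{ij}\la P\ra\longrightarrow\la P'\ra
\]
is a quasi-isomorphism on each summand, and thus a quasi-isomorphism. So $\la P'\ra$ is a retract of $\mu_{ij}\la P\ra$, and rule \eqref{r:band} applies.

\textbf{(ii):} Argue in the same way with $\mu_{0j}$, replacing $M_{\varepsilon_j}$ by $\tilde M_{\varepsilon_j}$ in all summands. Here we use that $k\otimes_AM_\bullet$ is the sequence $q^{-2}k\xrightarrow{G}k\xrightarrow{1}k$.
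\end{proof}

We treat the simplices of a simplicial complex $Y$ as sets of vertices, and we include the empty simplex. Recall that $Y$ is \emph{flag} if all its minimal non-faces have two elements. If $V$ is the vertex set of $Y$, let
\[
J_Y=\sum_{F\in Y}v_{V\setminus F}R_V.
\]
This ideal has the $k$-basis $\{v_T\mid V\setminus T\in Y\}$.

For a labelled complex without signs $+$, write $B(\gamma)=\{i\mid\varepsilon_i(\gamma)={-}\}$.

\begin{definition}
A \emph{model} for $Y$ is the chain complex $P$ of a finite cell complex, labelled with all levels zero and without signs $+$, that has the following property. For each $T\subset V$, the cells $\gamma$ with $B(\gamma)\subset T$ form a subcomplex $P_T$, which is contractible if $V\setminus T\in Y$ and empty otherwise.
\end{definition}

As a complex over $k$, we have $\la P\ra=\bigoplus_TP_T\otimes_\Z kv_T$. So for a model $P$, the augmentation $\la P\ra\to J_Y$ is a quasi-isomorphism.

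The basic example is the \emph{cubical cone}
\[
\square Y=\bigl\{z\in[0,1]^V\bigm|\{i\mid z_i>0\}\in Y\bigr\}.
\]
It has a cell $[F,\hat F]$ for each pair $F\subset\hat F\in Y$. On this cell, $z_i=1$ for $i\in F$, $0<z_i<1$ for $i\in\hat F\setminus F$, and $z_i=0$ otherwise. With the labels $B[F,\hat F]=V\setminus F$, the cubical cone is a model for $Y$. Indeed, the set of its points with $z_i=1$ for all $i\in V\setminus T$ is star-shaped if $V\setminus T\in Y$, and empty otherwise.

\begin{proposition}\label{prop:flag}
If $Y$ is a finite flag complex, then $J_Y$ is realizable. Hence so is every model for $Y$.
\end{proposition}
\begin{proof}
For each vertex $x\in V$, introduce the set of auxiliary indices
\[
T_x=\{(x,y,r)\mid y\in V,\ \{x,y\}\notin Y,\ 1\leq r\leq|V|\}.
\]
Label the chain complex of $[0,1]$ by $B(0)=\{x\}$, $B(1)=T_x$ and $B((0,1))=\{x\}\cup T_x$, with all levels zero. This is realizable, by rule \eqref{r:star} and \eqref{eq:interval}. By rule \eqref{r:sum}, so is the tensor product of these complexes over all $x$. That is the chain complex of the cube $[0,1]^V$. The cell $[F,\hat F]$ has the sign $-$ at $x$ if $x\notin F$, and at the elements of $T_x$ if $x\in\hat F$. Its other signs are $0$.

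For each non-edge $\{x,y\}$ and each $r$, merge $(y,x,r)$ into $(x,y,r)$. This raises the level by one precisely on the cells with $x,y\in\hat F$. Next dualize, ground the remaining auxiliary indices, and dualize again. The grounding does not change any level, because the dual has no signs $-$. We obtain a realizable $V$-labelled complex $P$. It is the chain complex of $[0,1]^V$, with
\[
B[F,\hat F]=V\setminus F,\qquad n[F,\hat F]=|V|\cdot\#\{\text{non-edges contained in }\hat F\}.
\]
Since $Y$ is flag, the cells of level zero form $\square Y$.

For $F\subset V$, let
\[
f_F=G^{-|V|}\,v_{V\setminus F}\prod_{i\in F}(-X_i)\ \in R_V[G^{-1}].
\]
These are orthogonal idempotents with sum $1$. Put $f=\sum_{F\in Y}f_F$. Then $G^{|V|}f\in J_Y$. Moreover, $f$ acts as the identity on $J_Y$, because $v_{V\setminus F}f_{F'}=0$ unless $F'\subset F$.

Define a chain map $\la P\ra\to R_V[G^{-1}]$ as multiplication by $G^{n(\gamma)}f$ on the summand of each vertex $\gamma$ of the cube, and as zero on the other summands. By the two facts just noted, it takes values in $J_Y$, and its restriction to $\la\square Y\ra$ is the augmentation. That restriction is a quasi-isomorphism, so $J_Y$ is a retract of $\la P\ra$.
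\end{proof}

We now pair two models, which eliminates all the variables.

\begin{proposition}\label{prop:pairing}
Let $P$ and $P'$ be models for two flag complexes with the same vertex set $V$, and let $w\colon V\to\Z_{>0}$. Give the basis element $\gamma\otimes\gamma'^*$ of $P\otimes_\Z P'^*$ the level
\[
\sum_{i\in B(\gamma)\setminus B(\gamma')}w(i).
\]
Then the resulting $\varnothing$-labelled complex is realizable.
\end{proposition}
\begin{proof}
First let $w=1$. The complex $P'\otimes_\Z P^*$, labelled by two copies of $V$, is realizable. For each $i\in V$, merge the copy of $i$ belonging to $P^*$ into the copy belonging to $P'$. The levels remain zero. The new sign at $i$ is $-$ if $i\in B(\gamma')$, it is $+$ if $i\in B(\gamma)\setminus B(\gamma')$, and it is $0$ otherwise. Dualizing and then grounding all of $V$ gives the complex in the statement.

For general $w$, choose a map $\pi\colon\tilde V\to V$ whose fibre over $i$ has $w(i)$ elements. If $Y$ is flag, then so is $\tilde Y=\{F\subset\tilde V\mid\pi(F)\in Y\}$. A model for $Y$ becomes a model for $\tilde Y$ when each $B(\gamma)$ is replaced by $\pi^{-1}B(\gamma)$, because its subcomplex for $T\subset\tilde V$ is then $P_{V\setminus\pi(\tilde V\setminus T)}$. Apply the first case to these models.
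\end{proof}

\section{Realizing knot-like complexes}\label{sec:main}
In this section we identify an admissible complex, equipped with a basis, with the corresponding $\varnothing$-labelled complex. We need two lemmas.

\begin{lemma}\label{lem:split}
Let $E$ be admissible, and let $E'$ be a subcomplex spanned by basis elements whose levels do not exceed the level of any other basis element. If $E'\otimes Z$ or $(E/E')\otimes Z$ is acyclic, then $E\cong E'\oplus E/E'$.
\end{lemma}
\begin{proof}
A bounded acyclic complex of free abelian groups is contractible. So the projection $E\otimes Z\to(E/E')\otimes Z$ has a section that is a chain map. It differs from the section given by the basis by a map into $E'\otimes Z$, and hence it does not raise levels. Inserting the appropriate powers of $G$ gives a homogeneous section of $E\to E/E'$.
\end{proof}

\begin{lemma}\label{lem:space}
For every knot-like complex $C$, there exist
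\begin{itemize}
\item a finite flag complex $Y$,
\item a full subcomplex $Y^\circ$ that triangulates a sphere of dimension at least two, such that $Y^\circ\hookrightarrow Y$ is a homotopy equivalence, and
\item a function $\lambda$ from the vertices of $Y$ to a set $\{0,\dots,N\}$,
\end{itemize}
with the following property. Let $\lambda(F)$ be the maximum of $\lambda$ on $F$, with $\lambda(\varnothing)=0$. Then the augmented simplicial chain complex of $Y$, with the levels $\lambda(F)$, is homotopy equivalent to a shift of $C$.
\end{lemma}
\begin{proof}
Shift $C$ so that its levels lie in $\{0,\dots,N-1\}$ for some $N$, and its homological degrees are at most $-2$. Let $C_{\leq j}\subset C\otimes Z$ be spanned by the basis elements of level at most $j$. This is the part of $C$ in quantum degree $-2j$.

Each $C_{\leq j}$ is a direct sum of complexes of the forms $\Z$ and $\Z\xrightarrow{m}\Z$ with $m\geq1$. It is therefore the reduced cellular chain complex of a wedge $W_j$ of spheres $S^r$ and Moore spaces $S^r\cup_me^{r+1}$, with $r\geq2$.

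Every chain map between two such summands is induced by a cellular map. Indeed, a non-zero chain map is of one of two kinds. It may send the top generator of the source to a multiple of the bottom generator of the target, in which case we collapse onto the top cell and map to the bottom sphere. Or it may be a map between Moore complexes in the same degrees, in which case we extend from the bottom sphere using $\pi_{r+1}(S^r\cup_m e^{r+1},S^r)\cong\Z$. Since these spaces are suspensions, maps can be added. So each inclusion $C_{\leq j}\to C_{\leq j+1}$ is induced by a cellular map $W_j\to W_{j+1}$.

Filter the reduced mapping telescope of $W_0\to\dots\to W_{N-1}$ by its initial segments. Its reduced chain complex has a filtered map to $C\otimes Z$ that is a quasi-isomorphism on each filtration step. Using simplicial approximation and simplicial mapping cylinders, replace the telescope by a finite simplicial complex of the same filtered homotopy type. This space is simply connected and has the homology of a sphere, because $C$ is knot-like. So it receives a simplicial homotopy equivalence from a triangulated sphere. Attach the simplicial mapping cylinder of that map at level $N$.

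Let $Y$ be the barycentric subdivision of the result, and $Y^\circ$ that of the sphere. Then $Y$ is flag, and $Y^\circ$ and all filtration steps are full subcomplexes. Let $\lambda$ assign to a vertex the first step containing it. Finally, a filtered chain map that is a quasi-isomorphism on each step gives a quasi-isomorphism of admissible complexes, and such a map is a homotopy equivalence.
\end{proof}

\begin{proposition}\label{prop:main}
Every knot-like complex $C$ is realizable.
\end{proposition}
\begin{proof}
Take $Y$, $Y^\circ$, $\lambda$ and $N$ from Lemma~\ref{lem:space}. Let $U$ and $Q\subset U$ be the vertex sets of $Y$ and $Y^\circ$. Choose new elements $\omega_1,\dots,\omega_N$, and put $\Omega_j=\{\omega_1,\dots,\omega_j\}$ and $V=U\sqcup\Omega_N$.

\smallskip
\textbf{Step 1: two models.} Let $P$ be the chain complex of $\square Y$, with the labels
\[
B[F,\hat F]=(U\setminus F)\cup\Omega_{\lambda(\hat F)}.
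\]
Let $Y^+$ be the flag complex on $V$ whose non-edges are those of $Y$ and the pairs $\{u,\omega_l\}$ with $u\in U$ and $l\leq\lambda(u)$. We claim that $P$ is a model for $Y^+$. Given $T\subset V$, let $j$ be maximal with $\Omega_j\subset T$. Then $P_T$ consists of the cells with $F\supset U\setminus T$ and $\lambda(\hat F)\leq j$. If $U\setminus T\in Y$ and $\lambda(U\setminus T)\leq j$, this set is star-shaped, and otherwise it is empty. That condition is equivalent to $V\setminus T\in Y^+$.

Let $P'$ be the chain complex of $\square Y^\circ$, with the labels $B[F',\hat F']=Q\setminus F'$. It is a model for the join of $Y^\circ$ with the simplex on $V\setminus Q$, which is flag.

Give weight $1$ to $\Omega_N$, weight $a=N+1$ to $U\setminus Q$, and weight $b=a(|U\setminus Q|+1)$ to $Q$. By Proposition~\ref{prop:pairing}, the complex $E=P\otimes_\Z P'^*$ is realizable, where the level of $[F,\hat F]\otimes[F',\hat F']^*$ is
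\[
\lambda(\hat F)+a\,|U\setminus(Q\cup F)|+b\,|F'\setminus F|.
\]
We will show that $C$ is a retract of $E$. Note that the differential of $E$ can only enlarge $F$ and only shrink $F'$. So the basis elements with $F'\subset F$ span a subcomplex $E_1$. They are precisely the basis elements of level less than $b$.

\smallskip
\textbf{Step 2: simplifying $E_1$.} For a set $I\subset U$, let $\partial_I\square Y$ be the union of the sets $\{z_u=1\}\subset\square Y$ for $u\in I$. Intersections of these sets are contractible or empty, and their nerve is the full subcomplex $Y|_I$. Hence $\partial_I\square Y\simeq Y|_I$, compatibly with inclusions of the sets $I$. The same applies to $Y^\circ$.

Fix a cell $[F,\hat F]$ of $P$. The basis elements of $E_1$ with this first factor all have the same level. With the differential of the second factor, they form the cochain complex of the pair
\[
(\square Y^\circ,\ \partial_{Q\setminus F}\square Y^\circ).
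\]
If $F\cap Q\neq\varnothing$, then $Y^\circ|_{Q\setminus F}$ is a deformation retract of the complement of the closed simplex $F\cap Q$ in the sphere $Y^\circ$. It is acyclic by Alexander duality, so the cochain complex of the pair is contractible. If $F\cap Q=\varnothing$, then this cochain complex does not depend on $F$, and its cohomology is a single copy of $\Z$.

It follows that the subcomplex of $E_1$ given by $F\cap Q\neq\varnothing$ is contractible over $k$. Dividing by it shows that $E_1$ is homotopy equivalent to a shift of the following complex $E_2$. It is the chain complex of the pair $(\square Y,\partial_Q\square Y)$, with basis the cells $[F,\hat F]$ such that $F\cap Q=\varnothing$, and with levels $\lambda(\hat F)+a|U\setminus(Q\cup F)|$.

\smallskip
\textbf{Step 3: $C$ is a retract of $E_2$.} The cells with $F\neq\varnothing$ span a subcomplex $E_3\subset E_2$, and their levels are less than $a|U\setminus Q|$. The homology of $E_3\otimes Z$ is
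\[
H_*(\partial_U\square Y,\partial_Q\square Y)\cong H_*(Y,Y^\circ)=0.
\]
The quotient $E_2/E_3$ has the basis $[\varnothing,\hat F]$ for $\hat F\in Y$, with levels $\lambda(\hat F)+a|U\setminus Q|$. Up to shift, it is the augmented simplicial chain complex of $Y$ with the levels $\lambda$, and so it is homotopy equivalent to a shift of $C$. By Lemma~\ref{lem:split}, it is a summand of $E_2$. This also shows that $E_1\otimes Z$ has total homology $\Z$.

\smallskip
\textbf{Step 4: $E_1$ is a summand of $E$.} Both cubical cones are contractible. So $E\otimes Z=\Hom_\Z(P',P)$ has total homology $\Z$, generated by the chain map of the inclusion $\square Y^\circ\subset\square Y$. This cycle involves only basis elements with $F=F'$, so it lies in $E_1\otimes Z$. Therefore $E_1\otimes Z\to E\otimes Z$ induces a surjection $\Z\to\Z$ on total homology, which must be an isomorphism. Hence $(E/E_1)\otimes Z$ is acyclic, and Lemma~\ref{lem:split} applies once more.
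\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
By Proposition~\ref{prop:main}, a shift of $C$ is a summand of $C(K_0)$, up to homotopy, for some knot $K_0$. Since $C$ and $C(K_0)$ are both knot-like, the homological shift is zero and the quantum shift is even.

We correct the quantum shift and the topological concordance class by the device used in the proof of \cite[Theorem~1.4(iii)]{Lew24}. If $J$ is strongly quasipositive, or the mirror image of such a knot, then $S(J)$ is represented by $q^{s_0(J)}k$ \cite[Proposition~8.6]{Lew24}. The two maps of this $Z$-equivalence compose to $\pm1$ on $q^{s_0(J)}k$, which is thus a summand of $C(J)$. So a connected sum with $J$ preserves the existence of our summand, and changes its quantum shift by $s_0(J)$.

Every knot is topologically concordant to a strongly quasipositive knot \cite{BF19}. Choose such a knot $J$ in the class of $-K_0$, so that $K_0\#J$ is topologically slice. The pretzel knot $P(3,-5,-7)$ is topologically slice and, up to mirroring, strongly quasipositive with $s_0=2$. Adding suitably many copies of it or of its mirror image to $K_0\#J$ makes the quantum shift zero.
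\end{proof}

\section{Further consequences}\label{sec:further}
\begin{proof}[Proof of Theorem~\ref{thm:onto}]
Let $C$ be knot-like, and let $C(K)\simeq C\oplus C'$ as in Theorem~\ref{thm:summand}. Then $C'\otimes Z$ is acyclic. So the inclusion of $C$ and the projection onto $C$ form a $Z$-equivalence, and $S(K)=[C]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rasmussen}]
\textbf{(i):} For every knot, $s_p=s_0$ for all but finitely many $p$ \cite[Section~4]{Sch22}. For the converse, recall that $s_c$ is the quantum degree of the unique free summand of the homology over $\mathbb F[G]$, for a field $\mathbb F$ of characteristic $c$. This defines a homomorphism on $\mathcal G$. The staircase
\[
\Sigma_{(p)}=\bigl[\,q^2k\oplus k\xrightarrow{(p\ \ G)}q^2k\,\bigr],
\]
placed in homological degrees $0$ and $1$, has $s_p=2$ and $s_c=0$ for $c\neq p$. Apply Theorem~\ref{thm:onto} to the class of
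\[
q^{n_0}\bigotimes_p\Sigma_{(p)}^{\otimes(n_p-n_0)/2},
\]
where negative powers stand for powers of the dual.

\textbf{(ii):} By \cite[Theorem~1.3]{Lip26}, there is a surjection $\mathcal G\to\Z^{\oplus\infty}\oplus\Z^{\oplus\infty}$ whose first component is $\frac12(s_0,s_2-s_0,s_3-s_0,\ldots)$. Its composite with $S|_{\mathcal C_{TS}}$ is a surjection onto a free abelian group, so it has a section. The image of the second summand under the section has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
If $E$ is admissible and $E\otimes Z$ is acyclic, then $k\oplus E$ is knot-like. By Theorem~\ref{thm:summand}, $E$ is therefore a summand of $C(K)$, up to homotopy, for some knot $K$. For (ii), take $E=[q^{-2r}k\xrightarrow{G^r}k]$.

For (i), take $E=[k\xrightarrow{m}k]\otimes[q^{-4}k\xrightarrow{G^2}k]$. The reduced Khovanov complex is obtained from $C(K)$ by the base change $k\to\Z$, $G\mapsto0$. The unreduced one is obtained by the base change $k\to\Z[X]/(X^2)$, $G\mapsto2X$ \cite{Nao06}. In both cases $G^2$ becomes zero, so $E$ contributes a summand $\Z/m$ to the homology.
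\end{proof}

\end{document}
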